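\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\ol{\overline}
\begin{document}

\title{On the invariance principle for a tagged particle in asymmetric zero-range dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tag one particle in an equilibrium zero-range process on $\Z^d$ whose finite-range jump law has non-zero mean. We prove that its centered, diffusively scaled position converges to a non-degenerate Brownian motion, with convergence of all moments, in every dimension $d\geq 1$. No monotonicity or spectral gap condition is placed on the rate $g$. In $d\geq 2$ the centered position is asymptotically a martingale. In $d=1$ it is a martingale plus an explicit linear function of the initial configuration.
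\end{abstract}

\noindent{\sl Abbreviated title}: Invariance principle for a tagged particle in zero-range.\\[.15cm]
{\sl AMS subject classifications}: Primary 60K35; secondary 60F17.

\section{Introduction and Results}

In Spitzer's zero-range process \cite{Spitzer}, particles walk on $\Z^d$ and interact only when they share a vertex. A configuration $\xi\in\N^{\Z^d}$ records the number $\xi_x$ of particles at each vertex $x$, and the process $\xi(t)$ has formal generator
$$(Lf)(\xi)=\sum_{x,j}p(j)g(\xi_x)\big[f(\xi-\delta_x+\delta_{x+j})-f(\xi)\big],$$
where $\delta_x$ consists of one particle at $x$. We keep the standing assumptions of \cite{S07}. The rate satisfies $g(0)=0$, $g(k)>0$ for $k\geq1$, $\sup_k|g(k+1)-g(k)|<\infty$ and $\liminf_k g(k)>0$. The probability $p$ has finite range, and its symmetrization $p_{\rm s}(j)=(p(j)+p(-j))/2$ is irreducible. After a time change we may take $p(0)=0$.

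Fix $0<\alpha<\liminf_k g(k)$. Let $R$ be the product measure with marginal $\mu(k)\propto\alpha^k/(g(1)\cdots g(k))$, and let $\rho$ and $\chi$ be the mean and variance of $\mu$. For some $\theta<1$ we have $\mu(n)/\mu(k)\leq C\theta^{n-k}$ whenever $n\geq k$, so $\mu$ has all moments. Here and below, $C$ is a constant which may depend on $g,p,\alpha,d$ and on the order of the moment being estimated.

Now tag a particle which starts at the origin, and let $x(t)$ be its position. With $(\tau_z\xi)_x=\xi_{x+z}$, the other particles, seen from the tagged one, form the ``reference'' process $\zeta(t)=\tau_{x(t)}\xi(t)-\delta_0$. Put
$$r(\zeta)=\frac{g(\zeta_0+1)}{\zeta_0+1},\qquad g_0(\zeta)=\zeta_0\,r(\zeta),\qquad g_x(\zeta)=g(\zeta_x)\ \ \mbox{for } x\neq0.$$
The function $r$ is bounded. The reference process has generator
$$(\cL f)(\zeta)=\sum_{x,j}p(j)g_x(\zeta)\big[f(\zeta-\delta_x+\delta_{x+j})-f(\zeta)\big]+\sum_jp(j)r(\zeta)\big[f(\tau_j\zeta)-f(\zeta)\big].$$
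We call the transition $\zeta\to\tau_j\zeta$ a $j$-shift. Let $Q$ be the law of $\xi-\delta_0$ under the Palm measure $(\xi_0/\rho)\,dR$. It is a product measure which differs from $R$ only at the origin, and
\begin{equation}\label{ibp}
\begin{gathered}
E_R[g(\xi_x)f(\xi)]=\alpha E_R[f(\xi+\delta_x)],\qquad E_Q[g_xf]=\alpha E_Q[f(\zeta+\delta_x)],\\
r\,dQ=(\alpha/\rho)\,dR.
\end{gathered}
\end{equation}

We use the following known facts; see \cite{Andjel,Saada,S01} and the summary in \cite[Sections 1 and 2]{S07}. The measure $R$ is invariant for $\xi(t)$, and $Q$ is invariant and ergodic for $\zeta(t)$. The time reversals of these stationary processes are the corresponding processes with jump law $p(-\cdot)$. Call $f$ Lipschitz if $|f(\zeta)-f(\zeta')|\leq C_f\sum_x\beta_x|\zeta_x-\zeta'_x|$, where $\beta_x=\sum_n2^{-n}p_{\rm s}^{*n}(x)$ is positive and summable. Bounded Lipschitz functions are a core for $\cL$ in $L^2(Q)$. For $u$ in the domain of $\cL$, the Dirichlet form $\cE(u)=E_Q[u(-\cL u)]$ equals
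\begin{equation}\label{dir}
\frac\alpha2\sum_{x,j}p(j)E_Q\big[(u(\zeta+\delta_{x+j})-u(\zeta+\delta_x))^2\big]+\frac{\alpha}{2\rho}\sum_jp(j)E_R\big[(u\circ\tau_j-u)^2\big].
\end{equation}
We write $P_\alpha$ and $E_\alpha$ for the process with $\zeta(0)$ distributed as $Q$, and $\|\cdot\|_q$ for the norm in $L^q(P_\alpha)$.

Let $m=\sum_jjp(j)$ and $v=(\alpha/\rho)m$. Compensating the jumps of the tagged particle gives
\begin{equation}\label{decomp}
x(t)-vt=M(t)+mA(t),\qquad A(t)=\int_0^th(\zeta(s))\,ds,\qquad h=r-\frac\alpha\rho .
\end{equation}
Here $E_Q[h]=0$, and $M(t)$ is a martingale with covariance matrix $tD_0$, where $D_0=(\alpha/\rho)\sum_jp(j)jj^T$ is positive definite.

Let us recall what is known about $x(t)$. The law of large numbers $x(t)/t\to v$ holds in equilibrium. When $m=0$ the position is a martingale, and the invariance principle follows \cite{Saada,S01}. For $m=0$ and $d=1$ there are also non-equilibrium results \cite{JLS}. The case $m\neq0$ was taken up by Sethuraman \cite{S07}. He showed that the variance is at least of order $t$ in all dimensions, and at most of order $t$ in $d=1$ and, under a spectral gap assumption, in $d\geq3$. He obtained a Brownian limit when $d=1$, $p(1)=1$, and $g(k)$ and $g(k)/k$ satisfy monotonicity conditions. To our knowledge, for non-linear $g$ the limit theorem has remained open in all other cases with a drift, as has the variance bound in $d=2$. See \cite[Section 10.5]{Snotes} for recent references.

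We settle the problem under the standing assumptions alone. From now on $m\neq0$. The first result bounds all moments.

\begin{theorem}\label{thm1}
In all dimensions $d\geq1$, and for every $q\geq2$, there is a constant $C$ such that
$$E_\alpha\big[|x(t)-vt|^q\big]\leq Ct^{q/2}\qquad\mbox{for } t\geq1.$$
\end{theorem}

Our main result is the invariance principle.

\begin{theorem}\label{thm2}
In all dimensions $d\geq1$, the limit $\kappa=\lim_{t\to\infty}t^{-1}E_\alpha[A(t)^2]$ exists and is finite. Under $P_\alpha$, as $T\to\infty$,
$$\Big(\frac{x(Tt)-vTt}{\sqrt T}\Big)_{t\geq0}\ \Rightarrow\ (B(t))_{t\geq0}$$
in Skorohod space, where $B$ is Brownian motion with covariance matrix
$$D=D_0+\kappa\,mm^T.$$
For each fixed $t$, all moments converge. Moreover, $\kappa=0$ if and only if $g(k)=g(1)k$ for all $k$.
\end{theorem}

Thus every genuine interaction strictly increases the diffusivity in the direction of the drift, relative to $D_0$. We can also say where the fluctuations come from. In $d=1$, let $c=(\alpha/\chi)m$, which is the velocity of density fluctuations, and for $y\in\R$ let
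$$S(y)=\sum_x\big(1_{\{x>0\}}-1_{\{x>y\}}\big)(\xi_x(0)-\rho)$$
be the signed excess of particles initially between $0$ and $y$.

\begin{theorem}\label{thm3}
Under $P_\alpha$ there is a square-integrable martingale $\cM(t)$, with stationary ergodic increments, such that as $t\to\infty$, in probability,
$$x(t)-vt=\begin{cases}\cM(t)+o(\sqrt t)&\mbox{if } d\geq2,\\[2pt]
\cM(t)-\rho^{-1}S((v-c)t)+o(\sqrt t)&\mbox{if } d=1.\end{cases}$$
\end{theorem}

In $d=1$ the initial configuration therefore contributes $\chi|v-c|/\rho^2$ to $D$.

For comparison, in simple exclusion with a drift the Brownian limit is known for nearest-neighbor jumps in $d=1$ \cite{Kipnis} and for $d\geq3$ \cite{SVY}, and there are variance bounds in the remaining cases \cite{S06}. In the one-dimensional nearest-neighbor model, the dependence of fluctuations on the initial configuration is described in \cite{FF,G}. The proof in \cite{SVY} uses a graded sector condition in $d\geq3$. We use no sector condition.

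Theorem \ref{thm1} is proved in Section 2. As in \cite{S07}, we use a test function which is linear in the occupation numbers. We take its coefficients from the Green function of the $p$-walk, and we compensate some of its jumps forward in time and the others backward, a variant of the forward-backward martingale method \cite{LZ,SVY}.

Theorem \ref{thm3} is proved in Section 3. We start from the resolvent equation, as in \cite{KV}, and build a corrector which is sublinear in space, as is done for divergence-free random drifts (see \cite{KLO,Fehrman}). The new step is to tag all particles at once. Sublinearity shows that nearby particles have almost the same error in their martingale approximations. The error can then be averaged over particles, and the average is a current of the unlabelled system. Theorem \ref{thm2} is deduced in Section 4.

\section{Proof of Theorem \ref{thm1}}

We need two standard inequalities. Suppose that a stationary Markov process makes transitions of type $b$ at rate $\gamma_b(\zeta)$. Let $U(t)$ be the martingale obtained by adding $F_b(\zeta(s-))$ at each such transition and subtracting the compensator. For $q\geq2$, the Burkholder--Rosenthal inequality, Jensen's inequality and stationarity give
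\begin{equation}\label{BR}
E|U(t)|^q\leq C\Big\{t^{q/2}E\Big[\Big(\sum_b\gamma_bF_b^2\Big)^{q/2}\Big]+t\sum_bE\big[\gamma_b|F_b|^q\big]\Big\}.
\end{equation}
Also, if the $Z_x$ are independent and centered, the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{MZ}
\Big\|\sum_xa_xZ_x\Big\|_q\leq C|a|\sup_x\|Z_x\|_q,\qquad\mbox{where } |a|^2=\sum_xa_x^2.
\end{equation}

For $a:\Z^d\to\R$ write
$$(\Pi a)_x=\sum_jp(j)a_{x+j},\qquad|\nabla a|^2=\sum_{x,j}p(j)(a_{x+j}-a_x)^2,$$
and define $w_x(\zeta)=g_x(\zeta)-r(\zeta)\zeta_x$. Note that $w_0=0$.

\begin{lemma}\label{linear}
For $a\in\ell^1(\Z^d)$, $q\geq2$ and $t\geq1$,
$$\Big\|\int_0^t\sum_x(\Pi a-a)_x\,w_x(\zeta(s))\,ds\Big\|_q\leq C\big(|a|+\sqrt t\,|\nabla a|\big).$$
\end{lemma}

{\it Proof.} The $w_x$ are bounded in $L^q(Q)$, so by truncation we may assume that $a$ has finite support. Let $\phi(\zeta)=\sum_xa_x(\zeta_x-\rho)$. The difference $\phi(\zeta(t))-\phi(\zeta(0))$ is the sum of the changes due to jumps of untagged particles and those due to shifts.

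An untagged jump from $x$ to $x+j$ changes $\phi$ by $a_{x+j}-a_x$. The sum of these changes is
$$U(t)+\int_0^t\sum_x(\Pi a-a)_x\,g_x(\zeta(s))\,ds,$$
where $U$ is a martingale. By (\ref{BR}) and Minkowski's inequality, $\|U(t)\|_q\leq C\sqrt t\,|\nabla a|$.

A $j$-shift which {\it ends} at $\zeta$ changes $\phi$ by
$$F_j(\zeta)=\phi(\zeta)-\phi(\tau_{-j}\zeta)=-\sum_x(a_{x+j}-a_x)(\zeta_x-\rho).$$
In the process reversed at time $t$, this transition is a $(-j)$-shift which {\it starts} at $\zeta$, and it has rate $p(j)r(\zeta)$. Since $\sum_x(\Pi a-a)_x=0$, the sum of the changes due to shifts is
$$U^*(t)-\int_0^t\sum_x(\Pi a-a)_x\,r(\zeta(s))\zeta_x(s)\,ds,$$
where $U^*$ is a martingale for the reversed process. By (\ref{MZ}), with the term $x=0$ estimated separately, $\|F_j\|_q\leq C|\nabla a|$ when $p(j)>0$, and $\|\phi\|_q\leq C|a|$. So (\ref{BR}) gives $\|U^*(t)\|_q\leq C\sqrt t\,|\nabla a|$.

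Adding the two contributions, we find that the integral in the lemma equals $\phi(\zeta(t))-\phi(\zeta(0))-U(t)-U^*(t)$. \qed

{\it Proof of Theorem \ref{thm1}.} Let $t\geq1$ and $\lambda=1/t$, and choose
$$a=\sum_{n\geq0}(1+\lambda)^{-n-1}\Pi^n\delta_0.$$
Then $a\geq0$, $\lambda\sum_xa_x=1$ and $\Pi a-a=\lambda a-\delta_0$. Pairing the last equation with $a$ gives
$$\lambda|a|^2+\tfrac12|\nabla a|^2=a_0\leq\sum_{n\geq0}p^{*n}(0)<\infty,$$
because a walk with non-zero mean is transient. Hence $|a|\leq C\sqrt t$ and $|\nabla a|\leq C$.

Since $w_0=0$,
$$\sum_x(\Pi a-a)_xw_x=\lambda\sum_xa_xw_x=-\rho h+\lambda\sum_xa_x(w_x+\rho h).$$
For $x\neq0$ we have $w_x+\rho h=(g(\zeta_x)-\alpha)-r(\zeta)(\zeta_x-\rho)$. Given $\zeta_0$, these variables are independent and centered, with uniformly bounded moments. By (\ref{MZ}), the last term in the display has $L^q$ norm at most $C\lambda|a|\leq C/\sqrt t$. Integrating over $[0,t]$ and applying Lemma \ref{linear}, we obtain $\|A(t)\|_q\leq C\sqrt t$.

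The same bound holds for $t\leq1$, as $h$ is bounded. Applying (\ref{BR}) to $M$ as well, we have
\begin{equation}\label{mom}
\|A(t)\|_q\leq C\sqrt t,\qquad\|M(t)\|_q\leq C(1+\sqrt t)\qquad\mbox{for all } t\geq0.
\end{equation}
The theorem follows from (\ref{decomp}). \qed

\section{Proof of Theorem \ref{thm3}}

We first construct the martingale. Let $u_\lambda=(\lambda-\cL)^{-1}h$ for $\lambda>0$. By (\ref{mom}),
\begin{equation}\label{res}
\lambda\|u_\lambda\|_2^2+\cE(u_\lambda)=E_Q[hu_\lambda]=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}E_\alpha[A(t)^2]\,dt\leq C.
\end{equation}
In particular $\cL u_\lambda+h=\lambda u_\lambda\to0$ in $L^2(Q)$ as $\lambda\to0$. Along some sequence $\lambda\to0$, the $u_\lambda$ converge weakly in the Hilbert space defined by the seminorm $\cE^{1/2}$. By Mazur's lemma, there are finite convex combinations $u^{(n)}$ of $\{u_\lambda:\lambda\leq1/n\}$ such that
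\begin{equation}\label{mazur}
\lim_{n,k\to\infty}\cE(u^{(n)}-u^{(k)})=0,\qquad\lim_{n\to\infty}\|\cL u^{(n)}+h\|_2=0.
\end{equation}

For $u$ in the domain of $\cL$, the martingale
$$N^u(t)=u(\zeta(t))-u(\zeta(0))-\int_0^t\cL u(\zeta(s))\,ds$$
has second moment $2t\cE(u)$. So $N^{u^{(n)}}(t)$ converges in $L^2$ to a martingale $N(t)$. This is an additive functional of the reference process, and hence
$$\cM(t)=M(t)+mN(t)$$
is a square-integrable martingale with stationary ergodic increments. Let $Y(t)=A(t)-N(t)$. Then $x(t)-vt=\cM(t)+mY(t)$. By (\ref{mom}) and (\ref{mazur}),
\begin{equation}\label{Y}
\|Y(t)\|_2\leq C\sqrt t,\qquad Y(t)=\lim_{n\to\infty}\big[u^{(n)}(\zeta(0))-u^{(n)}(\zeta(t))\big]\ \mbox{ in } L^2.
\end{equation}

To identify $Y(t)$, we label all particles. Start $\xi(\cdot)$ from $R$, and at each jump choose the particle which moves uniformly among those at the departure vertex. Denote the law of this system by $\bP$. Particle $k$ has position $X_k(t)$ and its own reference process $\zeta^k(t)=\tau_{X_k(t)}\xi(t)-\delta_0$. For a functional $Z$ of the reference process, let $Z_k$ be its value for particle $k$. By the definition of $Q$ and translation invariance,
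\begin{equation}\label{campbell}
\bE\sum_{k:X_k(0)=x}Z_k=\rho\,E_\alpha[Z]\qquad\mbox{for } x\in\Z^d.
\end{equation}
We realize $P_\alpha$ on the same space, by weighting $\bP$ with $\xi_0(0)/\rho$ and tagging a uniformly chosen particle at the origin. Functionals without a subscript refer to the tagged particle.

Fix a smooth probability density $\psi$ supported in the unit ball of $\R^d$. For $t,K\geq1$ set
$$\ell=K\sqrt t,\qquad\psi_\ell(y)=\ell^{-d}\psi(y/\ell),\qquad\ol Z=\frac1\rho\sum_k\psi_\ell(X_k(0))Z_k.$$
By (\ref{campbell}), $\bE|\ol Z|\leq CE_\alpha|Z|$. Call a family of random variables $W_{t,K}$ {\it negligible} if, for every $\epsilon>0$,
$$\lim_{K\to\infty}\limsup_{t\to\infty}P_\alpha\big(|W_{t,K}|>\epsilon\sqrt t\big)=0.$$
If $W_{t,K}$ does not depend on which particle is tagged, it is enough to check this under $\bP$, since the weight $\xi_0(0)/\rho$ is square-integrable. Finally, define
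$$I(t)=\frac1\rho\int_0^t\sum_x\psi_\ell(x-vs)\Big[g(\xi_x(s))-\frac\alpha\rho\,\xi_x(s)\Big]ds,$$
which involves only the unlabelled process. The following two statements are proved in subsections 3.1 and 3.2.

\begin{prop}\label{average}
In all $d\geq1$, $Y(t)-I(t)$ is negligible.
\end{prop}

\begin{prop}\label{oned}
In $d=1$, $\rho mI(t)+S((v-c)t)$ is negligible.
\end{prop}

{\it Proof of Theorem \ref{thm3}.}

{\it Case $d\geq2$.} Under $R$, the variables $g(\xi_x)-(\alpha/\rho)\xi_x$ are independent and centered. By stationarity,
$$\bE[I(t)^2]\leq Ct^2\ell^{-d}\leq Ct/K^2.$$
So $Y(t)$ is negligible by Proposition \ref{average}. As $Y(t)$ does not depend on $K$, this means that $Y(t)/\sqrt t\to0$ in probability.

{\it Case $d=1$.} By the two propositions, $mY(t)+\rho^{-1}S((v-c)t)$ is negligible. It also does not depend on $K$. \qed

\subsection{Averaging Over Particles}

Since $\ol{A(t)}=\ol{N(t)}+\ol{Y(t)}$, Proposition \ref{average} follows from Lemmas \ref{lemY}, \ref{lemN} and \ref{lemA} below. We begin with the sublinearity of the corrector. For $z\in\Z^d$, define the seminorm
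$$\Gamma_z(u)=E_R\big[\xi_0\xi_z\,|u(\tau_z\xi-\delta_0)-u(\xi-\delta_0)|\big].$$

\begin{lemma}\label{sub}
As $\ell\to\infty$, $\ \sup_n\max_{|z|\leq\ell}\Gamma_z(u^{(n)})=o(\ell)$.
\end{lemma}

{\it Proof.} We may assume $z\neq0$. Translation invariance and the Schwarz inequality give
$$\Gamma_z(u)\leq\rho E_Q[(\zeta_z+\zeta_{-z})|u|]\leq C\|u\|_2.$$
Next, note that $\tau_z\xi-\delta_0=\tau_z(\xi-\delta_z)$, and add and subtract $u(\xi-\delta_z)$. Since $\inf_{k\geq1}g(k)>0$, the Schwarz inequality and (\ref{ibp}) give
\begin{align*}
\Gamma_z(u)^2&\leq CE_R\big[g(\xi_z)\big(u(\tau_z(\xi-\delta_z))-u(\xi-\delta_z)\big)^2\big]\\
&\qquad+CE_R\big[g(\xi_0)g(\xi_z)\big(u(\xi-\delta_z)-u(\xi-\delta_0)\big)^2\big]\\
&=C\alpha E_R\big[(u\circ\tau_z-u)^2\big]+C\alpha^2E_R\big[(u(\xi+\delta_0)-u(\xi+\delta_z))^2\big].
\end{align*}
Join $0$ to $z$ by at most $C|z|$ steps in the support of $p_{\rm s}$, and telescope both differences along this path. The measure $R$ is translation invariant and $dR/dQ$ is bounded, so (\ref{dir}) yields $\Gamma_z(u)\leq C|z|\cE(u)^{1/2}$.

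Given $\epsilon>0$, choose $n_0$ with $\cE(u^{(n)}-u^{(n_0)})\leq\epsilon^2$ for $n\geq n_0$. The two bounds show that
$$\sup_n\Gamma_z(u^{(n)})\leq C\epsilon|z|+C\max_{n\leq n_0}\|u^{(n)}\|_2,$$
and the lemma follows. \qed

\begin{lemma}\label{lemY}
$Y(t)-\ol{Y(t)}$ is negligible.
\end{lemma}

{\it Proof.} We drop the argument $t$ and write
$$Y-\ol Y=(1-\ol1)Y+\frac1\rho\sum_k\psi_\ell(X_k(0))(Y-Y_k).$$
The first term is negligible, by (\ref{Y}) and because $\ol1\to1$ in $L^2(\bP)$ as $\ell\to\infty$.

Call particle $k$ good if $|X_k(t)-X_k(0)-vt|\leq\ell$, and bad otherwise. By Theorem \ref{thm1}, the tagged particle is bad with probability at most $C/K^2$. The bad particles contribute at most $|Y|\,\ol{1_{\rm bad}}+\ol{|Y|1_{\rm bad}}$ to the second term. This is negligible, since
$$\bE\big[\ol{1_{\rm bad}}\big]\leq C/K^2,\qquad\bE\big[\ol{|Y|1_{\rm bad}}\big]\leq C\sqrt t/K.$$

If the tagged particle and particle $k$ are both good, and $|X_k(0)|\leq\ell$, then $|X_k(s)-x(s)|\leq3\ell$ for both $s=0$ and $s=t$. Let $\mathcal G$ be the set of all $k$ with this last property. It remains to bound $\ell^{-d}\sum_{k\in\mathcal G}|Y-Y_k|$.

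For fixed $s$, the sum below is a function of $\zeta(s)$, which has law $Q$. Therefore
$$E_\alpha\sum_{k:|X_k(s)-x(s)|\leq3\ell}\big|u(\zeta^k(s))-u(\zeta(s))\big|=\frac1\rho\sum_{|z|\leq3\ell}\Gamma_z(u).$$
For fixed $t$, the limit in (\ref{Y}) holds almost surely along a subsequence. By (\ref{campbell}) it then holds for all particles simultaneously. Apply Fatou's lemma and the last display at $s=0$ and $s=t$. This gives
$$\ell^{-d}E_\alpha\sum_{k\in\mathcal G}|Y-Y_k|\leq C\sup_n\max_{|z|\leq3\ell}\Gamma_z(u^{(n)}).$$
By Lemma \ref{sub}, the right side is $o(\sqrt t)$ for each fixed $K$. \qed

\begin{lemma}\label{lemN}
$\ol{N(t)}$ is negligible.
\end{lemma}

{\it Proof.} By the core property, each $u^{(n)}$ can be approximated in the seminorm $\cE^{1/2}$ by bounded Lipschitz functions. Such a function $f$ is in turn approximated by the local functions $f(\zeta1_{\{|x|\leq k\}})$ as $k\to\infty$, by dominated convergence in (\ref{dir}). So, given $\epsilon>0$, there is a bounded local $f$ with $\|N(t)-N^f(t)\|_2\leq\epsilon\sqrt t$ for all $t$. Then
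$$\bE\big|\ol{N(t)}-\ol{N^f(t)}\big|\leq C\epsilon\sqrt t.$$

The $N^f_k$ are martingales in the filtration of the labelled system. They have finite variation and bounded jumps. There is $\ell_0=\ell_0(f)$ such that $N^f_k$ jumps only when some particle leaves a vertex within distance $\ell_0$ of $X_k$. At such a time $s$, at most $\nu(\zeta^k(s-))$ of these martingales jump, where $\nu(\zeta)=1+\sum_{|z|\leq2\ell_0}\zeta_z$. Also, the jump rate of $N_k^f$ is at most $C\nu(\zeta^k)$. By the Schwarz inequality and (\ref{campbell}),
\begin{align*}
\bE\Big[\ol{N^f(t)}^{\,2}\Big]&\leq\frac1{\rho^2}\,\bE\sum_k\psi_\ell(X_k(0))^2\sum_{s\leq t}\nu(\zeta^k(s-))\big(\Delta N^f_k(s)\big)^2\\
&\leq C_f\,t\,E_Q[\nu^2]\sum_x\psi_\ell(x)^2.
\end{align*}
This is $O(t\ell^{-d})=o(t)$. As $\epsilon$ is arbitrary, the lemma follows. \qed

In the next lemma we let the weights $\psi_\ell$ move with the particles. The error is an iterated integral against $dA$. It can be controlled because the drift in (\ref{decomp}) is a scalar process times a fixed vector.

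\begin{lemma}\label{lemA}
$\bE\big|I(t)-\ol{A(t)}\big|\leq C\sqrt t/K$.
\end{lemma}

{\it Proof.} The sum of $h(\zeta^k(s))$ over the particles located at $x$ at time $s$ is $g(\xi_x(s))-(\alpha/\rho)\xi_x(s)$. Hence
$$I(t)=\frac1\rho\sum_k\int_0^t\psi_\ell(X_k(s)-vs)\,dA_k(s).$$
By (\ref{decomp}) and (\ref{campbell}), $\bE|I(t)-\ol{A(t)}|\leq\sum_xE_\alpha|J_x|$, where
$$J_x=\int_0^t\big[\psi_\ell(x+M(s)+mA(s))-\psi_\ell(x)\big]dA(s).$$
For $y\in\R^d$ and $b\in\R$, let
$$G_x(y,b)=\int_0^b\big[\psi_\ell(x+y+mb')-\psi_\ell(x)\big]db'.$$
Since $A$ is continuous, It\^o's formula gives
\begin{equation}\label{ito}
J_x=G_x(M(t),A(t))-\int_0^t\nabla_yG_x(M(s-),A(s))\cdot dM(s)-\sum_{s\leq t}e_x(s),
\end{equation}
where
$$e_x(s)=G_x(M(s),A(s))-G_x(M(s-),A(s))-\nabla_yG_x(M(s-),A(s))\cdot\Delta M(s).$$

Put $\omega_x=\ell^{-d}(1+|x|/\ell)^{-d-1}$, so that $\sum_x\omega_x\leq C$. As $\psi$ has compact support,
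$$|\nabla^i\psi_\ell(x+z)|\leq C\ell^{-i}\omega_x(1+|z|/\ell)^{d+1}\qquad\mbox{for } i=1,2,\ z\in\R^d.$$
Let $W(s)=|M(s)|+|A(s)|$ and $\Theta(s)=(1+W(s)/\ell)^{d+1}$. By (\ref{mom}), for every $q$ and $s\leq t$ we have $\|W(s)\|_q\leq C\sqrt t$ and $\|\Theta(s)\|_q\leq C$, uniformly in $K\geq1$.

The first term in (\ref{ito}) is bounded by $C\omega_xW(t)^2\Theta(t)/\ell$, so its $L^1$ norm is at most $C\omega_xt/\ell$. The integrand in the second term is bounded by $C\omega_xW(s-)\Theta(s-)/\ell$. The jumps of $M$ have bounded size and bounded rate, so this term has $L^2$ norm at most $C\omega_xt/\ell$. Finally, $e_x(s)$ vanishes except at jumps of $M$, where $|e_x(s)|\leq C\omega_xW(s-)\Theta(s-)/\ell^2$. The third term therefore has $L^1$ norm at most $C\omega_xt^{3/2}/\ell^2$. Sum over $x$, and recall that $\ell=K\sqrt t$. \qed

\subsection{Estimates in $d=1$}

This subsection concerns only the stationary process $\xi(\cdot)$ under $\bP$. Put
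$$V(k)=g(k)-\alpha-\frac\alpha\chi(k-\rho),\qquad y_s=vt-c(t-s).$$
We need the following Boltzmann--Gibbs estimate. The idea of proving such an estimate by moving one factor along a flow, without a spectral gap, comes from \cite{GJS,JM}.

\begin{lemma}\label{BG}
With $b_x(s)=\psi_\ell(x-y_s)$,
$$\bE\Big[\Big(\int_0^t\sum_xb_x(s)V(\xi_x(s))\,ds\Big)^2\Big]\leq Ct/K.$$
\end{lemma}

{\it Proof.} Write $(T_yH)(\xi)=g(\xi_y)H(\xi-\delta_y)$. We claim that for any finite family of local functions $H_y(s,\xi)$, continuous in $s$ and of polynomial growth in $\xi$,
\begin{equation}\label{fb}
\bE\Big[\Big(\int_0^t\sum_y\big((T_y-T_{y+1})H_y\big)(s,\xi(s))\,ds\Big)^2\Big]\leq C\int_0^t\sum_yE_R[H_y(s,\cdot)^2]\,ds.
\end{equation}
Let $p(j)>0$. At each jump from a vertex $y$ to $y+j$, add up the quantity $H_y(s,\xi(s-)-\delta_y)=H_y(s,\xi(s)-\delta_{y+j})$. The compensator of this sum is $p(j)\int_0^t\sum_yT_yH_y\,ds$ for the forward process, and $p(j)\int_0^t\sum_yT_{y+j}H_y\,ds$ for the reversed process. By (\ref{ibp}), each of the two compensated sums has second moment $\alpha p(j)\int_0^t\sum_yE_R[H_y^2]\,ds$. Subtracting them proves (\ref{fb}) with $T_{y+j}$ in place of $T_{y+1}$. To get (\ref{fb}) itself, write $1$ as a finite sum of elements of the support of $p_{\rm s}$, telescope, and re-index the family $H_y$ in each term.

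Now define
$$F(k)=\frac1{\alpha\mu(k)}\sum_{n>k}V(n)\mu(n).$$
The bound on $\mu(n)/\mu(k)$ gives $|F(k)|\leq C(1+k)$. Since $V$ has mean zero under $\mu$,
$$V(k)=g(k)F(k-1)-\alpha F(k),$$
where the first term is absent for $k=0$. Moreover $F$ has mean zero, because $\sum_kkg(k)\mu(k)=\alpha(\rho+1)$ and so $\alpha\sum_kF(k)\mu(k)=\sum_kkV(k)\mu(k)=0$.

Let $n=\lceil\sqrt t\,\rceil$ and $F_x(\xi)=F(\xi_x)$. As $T_yF_x=g(\xi_y)F_x$ for $y\neq x$, we have
$$V(\xi_x)=\frac1n\sum_{y=x+1}^{x+n}F(\xi_x)(g(\xi_y)-\alpha)+\sum_{i=0}^{n-1}\Big(1-\frac in\Big)(T_{x+i}-T_{x+i+1})F_x.$$
Multiply by $b_x(s)$ and sum over $x$, noting that $\sum_xb_x(s)^2\leq C/\ell$. The products $F(\xi_x)(g(\xi_y)-\alpha)$ with $x<y$ are orthogonal, so the first part has second moment at most $C/(n\ell)$. The second part is $\sum_y(T_y-T_{y+1})H_y$, where
$$H_y=\sum_{i=0}^{n-1}\Big(1-\frac in\Big)b_{y-i}(s)F_{y-i},\qquad\sum_yE_R[H_y^2]\leq\frac{Cn}\ell .$$
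By stationarity and (\ref{fb}), the expectation in the lemma is at most $Ct^2/(n\ell)+Ctn/\ell\leq Ct/K$. \qed

{\it Proof of Proposition \ref{oned}.} Let $\Psi_\ell(y)=\int_{-\infty}^y\psi_\ell$ and
$$f_s(x)=\Psi_\ell(x-vs)-\Psi_\ell(x-y_s).$$
Then $f_s$ has finite support and $f_t=0$. Dynkin's formula for $\sum_xf_s(x)(\xi_x(s)-\rho)$ reads
\begin{align*}
-\sum_xf_0(x)(\xi_x(0)-\rho)=U(t)&+\int_0^t\sum_x\partial_sf_s(x)(\xi_x(s)-\rho)\,ds\\
&+\int_0^t\sum_x(\Pi f_s-f_s)(x)\big(g(\xi_x(s))-\alpha\big)ds,
\end{align*}
where $U$ is a martingale with $\bE[U(t)^2]=\alpha\int_0^t|\nabla f_s|^2ds\leq Ct/\ell$. We have
\begin{align*}
\partial_sf_s(x)&=-v\psi_\ell(x-vs)+c\,b_x(s),\\
(\Pi f_s-f_s)(x)&=m\psi_\ell(x-vs)-m\,b_x(s)+O(\ell^{-2}).
\end{align*}
The error term is supported on $O(\ell)$ vertices, so its contribution has second moment at most $Ct^2\ell^{-3}=o(t)$. Since $v=(\alpha/\rho)m$ and $c=(\alpha/\chi)m$, it follows that, up to negligible terms,
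$$-\sum_xf_0(x)(\xi_x(0)-\rho)=\rho mI(t)-m\int_0^t\sum_xb_x(s)V(\xi_x(s))\,ds.$$
The last integral is negligible by Lemma \ref{BG}. Finally, $y_0=(v-c)t$, and the bounded function $f_0(x)$ agrees with $1_{\{x>0\}}-1_{\{x>y_0\}}$ outside a set of $O(\ell)$ vertices. So the left side differs from $-S((v-c)t)$ by a variable with second moment $O(\ell)=o(t)$. \qed

\section{Proof of Theorem \ref{thm2}}

We use two further lemmas. The first is the matrix form of an identity from the proof of Theorem 1 in \cite{S07}, and we recall the argument.

\begin{lemma}\label{cov}
The covariance matrix of $x(t)$ is $tD_0+E_\alpha[A(t)^2]\,mm^T$.
\end{lemma}

{\it Proof.} The number of $j$-shifts in $[0,s]$ has the same compensator $p(j)\int_0^sr(\zeta(s'))\,ds'$ for the forward process and for the process reversed at time $s$. So $M(s)$ is also the final value of a martingale for the reversed process, and $E_\alpha[M(s)\,|\,\zeta(s)]=0$. Hence $E_\alpha[M(t)h(\zeta(s))]=E_\alpha[M(s)h(\zeta(s))]=0$ for $s\leq t$. Thus $E_\alpha[M(t)A(t)]=0$, and the claim follows from (\ref{decomp}). \qed

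\begin{lemma}\label{pos}
For $u$ in the domain of $\cL$, $\ |E_Q[h\,\cL u]|\leq C\cE(u)^{1/2}$.
\end{lemma}

{\it Proof.} It is enough to treat bounded Lipschitz $u$. By (\ref{ibp}),
\begin{align*}
E_Q[h\,\cL u]&=\alpha\sum_{x,j}p(j)E_Q\big[h(\zeta+\delta_x)\big(u(\zeta+\delta_{x+j})-u(\zeta+\delta_x)\big)\big]\\
&\qquad+\frac\alpha\rho\sum_jp(j)E_R\big[h\,(u\circ\tau_j-u)\big].
\end{align*}
Since $\sum_x|u(\zeta+\delta_x)-u(\zeta)|$ is bounded, we have $\sum_x(u(\zeta+\delta_{x+j})-u(\zeta+\delta_x))=0$. We may therefore replace $h(\zeta+\delta_x)$ by $h(\zeta+\delta_x)-h(\zeta)$, which vanishes unless $x=0$. Now apply the Schwarz inequality and (\ref{dir}). \qed

{\it Proof of Theorem \ref{thm2}.} (1) {\it Finite-dimensional distributions.} Let $D_1$ be the covariance matrix of $\cM(1)$. We use the central limit theorem for square-integrable martingales with stationary ergodic increments in its conditional form \cite[Section 2.1]{KLO}. It gives, for $y\in\R^d$ and $t\geq0$,
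$$E_\alpha\big[e^{iy\cdot\cM(Tt)/\sqrt T}\,\big|\,\zeta(0)\big]\ \to\ e^{-t\,y\cdot D_1y/2}\qquad\mbox{in } L^1.$$
By the Markov property, stationarity and successive conditioning, the same holds jointly for finitely many increments. So the finite-dimensional distributions of $\cM(T\cdot)/\sqrt T$, given $\zeta(0)$, converge in probability to those of a Brownian motion with covariance $D_1$.

In $d=1$, the process $S((v-c)T\cdot)/\sqrt T$ is a function of $\zeta(0)$. By Donsker's theorem it converges to a Brownian motion with variance $\chi|v-c|$. The conditional convergence just proved shows that the two processes converge jointly, to independent limits. By Theorem \ref{thm3}, the finite-dimensional distributions of $(x(Tt)-vTt)/\sqrt T$ converge to those of a Brownian motion with covariance
$$D=D_1\quad\mbox{if } d\geq2,\qquad D=D_1+\chi|v-c|/\rho^2\quad\mbox{if } d=1.$$

(2) {\it Tightness.} By (\ref{mom}) and stationarity, $E_\alpha|A(t)-A(s)|^4\leq C|t-s|^2$. So the continuous processes $A(T\cdot)/\sqrt T$ are tight by Kolmogorov's criterion. The martingale $M$ has bounded jumps, and its predictable bracket at time $t$, divided by $t$, tends to $D_0$ by the ergodic theorem. Hence $M(T\cdot)/\sqrt T$ converges to a Brownian motion. Tightness in Skorohod space now follows from (\ref{decomp}).

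(3) {\it Moments and covariance.} By Theorem \ref{thm1}, all powers of $|x(Tt)-vTt|/\sqrt T$ are uniformly integrable as $T\to\infty$, so all moments converge. In particular, the covariance matrix of $x(t)$ divided by $t$ tends to $D$. As $m\neq0$, Lemma \ref{cov} shows that $\kappa$ exists, is finite, and satisfies $D=D_0+\kappa mm^T$.

(4) {\it Positivity of $\kappa$.} If $g$ is linear, then $h=0$ and $\kappa=0$. Conversely, suppose $\kappa=0$. By (\ref{res}), $\lambda\|u_\lambda\|_2^2+\cE(u_\lambda)\to\kappa/2=0$ as $\lambda\to0$. Lemma \ref{pos} then gives
$$E_Q[h^2]=\lambda E_Q[hu_\lambda]-E_Q[h\,\cL u_\lambda]\to0.$$
So $h=0$ almost surely. Every value of $\zeta_0$ has positive probability, and therefore $g(k)/k$ is constant for $k\geq1$. \qed

\end{document}
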